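\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\O{\mathcal{O}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\rat{\dashrightarrow}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\SRC}{SRC}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Simultaneous rationality in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

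\begin{abstract}
We prove that the fibers of a family of rational varieties over an
algebraically closed field can be parameterized simultaneously once the
family is multiplied by $\P^1$. This holds locally on an alteration of the
base, and globally over a smooth curve with rational generic fiber. It
strengthens the specialization theorems of de Fernex--Fusi for threefolds and
of Kontsevich--Tschinkel for smooth families to statements about birational
maps. The result is sharp: the factor $\P^1$ cannot be omitted in any
dimension greater than one.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X \to T$ be a flat morphism onto a variety over an algebraically
closed field $k$, with geometrically integral fibers of dimension $n \ge 1$.
We call $f$ a family of varieties, and we write $\Rat(f)$ and $\SRC(f)$ for
the sets of points of $T$, closed or not, whose geometric fiber is rational,
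respectively separably rationally connected. De Fernex and Fusi \cite{dFF13}
showed that if $f$ is projective and $n = 3$, then $\Rat(f)$ is a countable
union of closed subsets of $\SRC(f)$. Kontsevich and Tschinkel \cite{KT19},
following work of Nicaise and Shinder \cite{NS19} on stable rationality,
proved that $\Rat(f)$ is closed under specialization for smooth proper
families of any dimension in characteristic zero; see also \cite{NO21}. In
dimension four and higher the first theorem fails even for terminal fibers
\cite{Tot16,Per17}, and countable unions are needed even for smooth families
\cite{HPT18}.

These theorems assert that the special fiber has a birational
parameterization. They do not assert that it has one which is a limit of
birational parameterizations of the nearby fibers, and a given birational map
$X \rat \P^n \times T$ may well contract the special fiber. Let us say that
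$X$ is \emph{rational over $T$} if some open subset of $X$ \emph{meeting every
fiber} is isomorphic over $T$ to an open subset of $\P^n \times T$.

\begin{question}
\label{q}
If $\Rat(f) = T$, is $X$ rational over $T$, at least locally and after a base
change?
\end{question}

We show that the answer is negative for every $n \ge 2$, and that it becomes
positive, in every dimension and characteristic, after adding a single
variable. Recall that an alteration is a proper, surjective, generically
finite morphism of varieties.

\begin{thm}
\label{t:main}
Let $f \colon X \to T$ be a family of varieties over an algebraically closed
field, with $\Rat(f) = T$.
\begin{enumerate}
\item[(a)]
There are an alteration $T' \to T$ and an open cover $T' = \bigcup T_i'$ such
that $X_{T'_i} \times \P^1$ is rational over $T'_i$ for every $i$.
\item[(b)]
If $T$ is a smooth curve and the generic fiber is rational over $k(T)$, then
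$X \times \P^1$ is rational over $T$. That is, there is one birational map
$X \times \P^1 \rat \P^{n+1} \times T$ over $T$ which restricts to a
birational map on every fiber.
\end{enumerate}
\end{thm}

Composing with a Cremona transformation, one can prescribe the map on any one
closed fiber. Together with the results quoted above, the theorem gives the
following stronger form of both.

\begin{cor}
\label{c:main}
Let $f \colon X \to T$ be a projective family of varieties whose geometric
generic fiber is rational. Assume that either
\begin{enumerate}
\item[(i)] $n = 3$ and $\SRC(f) = T$, or
\item[(ii)] $f$ is smooth and $k$ has characteristic zero.
\end{enumerate}
Then assertions {\rm (a)} and {\rm (b)} of Theorem~\ref{t:main} hold for $f$.
\end{cor}

In case (i) there is no restriction on the singularities or on the
characteristic. So along any subvariety contained in one of the closed subsets
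of $\SRC(f)$ found in \cite{dFF13}, rationality constructions specialize, at
the cost of a base change and one extra variable. The extra variable cannot be
saved, already for threefolds.

\begin{thm}
\label{t:sharp}
For every $n \ge 2$ there is a projective family $X \to \A^1$ of complex
rational varieties of dimension $n$, isomorphic to the trivial family with
fiber $\P^n$ away from the origin, with the following property. If $T$ is a
variety and $T \to \A^1$ is a dominant morphism whose image contains the
origin, then $X_T$ is not rational over $T$.
\end{thm}

In particular, birational cancellation fails over a curve: in this example
$X \times \P^1$ is rational over $\A^1$ and $X$ is not.

To prove Theorem~\ref{t:main} we regard the special fiber as a valuation on a
rational function field, and move it to the Gauss valuation by Cremona
transformations. The extra variable allows us to exchange one coordinate at a
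time. By such exchanges we first reduce to the valuation given by a tubular
neighborhood of a hypersurface, and then change the embedding of the
hypersurface.

Several ideas come from earlier work. The closest result known to us is
Asanuma's theorem that, over a regular local ring, a fibration in affine
spaces is trivial after multiplication by an affine space \cite{Asa87}. The
change of embedding is modeled on the proof by Mella and Polastri \cite{MP09}
that birational embeddings of codimension at least two are Cremona equivalent,
and the reduction to tubular neighborhoods uses the dilatations of N\'eron's
smoothening process \cite[Chapter~3]{BLR90}. The obstruction behind
Theorem~\ref{t:sharp} is the classical one to straightening a hypersurface by
Cremona transformations, which goes back to Coolidge for plane curves
(cf.~\cite{MP12}). We transport it to the special fiber with the minimal model
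program, as in the proof of the invariance of log plurigenera in \cite{HMX13}.

Two things are not done here. The rationality of the individual fibers is an
input, so we obtain no new case of its specialization in positive
characteristic. Also, the special fiber in Theorem~\ref{t:sharp} is singular,
and we do not know whether the factor $\P^1$ is needed for smooth proper
families.

\section{General properties}

A \emph{family} over an integral scheme $T$ is a flat, finitely presented
$T$-scheme with geometrically integral fibers of dimension $n$. Rationality
over $T$ is defined as above, and is preserved by base change.

Let $V$ be a valuation ring with maximal ideal $\fm$, fraction field $K$ and
residue field $\kappa$. Residues are denoted by a bar. The \emph{Gauss
valuation} on $K(x_1,\dots,x_n)$ is the one with ring $V[x]_{\fm V[x]}$. It is
the only extension of the valuation of $K$ for which the $x_i$ are integral
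and have algebraically independent residues over $\kappa$. We will often use
that the transcendence degree of an extension of valued fields is at least
that of the residue field extension.

\begin{lem}
\label{l:local}
Let $X$ be a finitely presented $V$-scheme, and let $\xi$ be a generic point
of the closed fiber at which $X$ is smooth over $V$ of relative dimension $n$.
Put $\O = \O_{X,\xi}$.
\begin{enumerate}
\item[(a)] $\O$ is a valuation ring with the same value group as $V$.
\item[(b)] If $V$ has rank one and the residues of $u_1,\dots,u_n \in \O$
generate the residue field of $\O$ over $\kappa$, then $K(u_1,\dots,u_n)$ is
dense in the fraction field of $\O$.
\item[(c)] If $X$ is a family, then it is rational over $V$ if and only if its
function field is generated over $K$ by $n$ elements of $\O$ with
algebraically independent residues.
\end{enumerate}
\end{lem}

\begin{proof}
Lifts of a separating transcendence basis of the residue field define a map to
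$\A^n_V$ that is \'etale at $\xi$. Thus $\O$ is a localization of an \'etale
algebra over the Gauss valuation ring, which gives (a) by
\cite[Tag~0ASJ]{Stacks}. In the situation of (b), the two rings have the same
residue field, hence the same henselization, hence the same completion. The
condition in (c) says that $\O$ is $V$-isomorphic to the Gauss valuation ring.
Such an isomorphism extends to open neighborhoods, and by flatness any
neighborhood of $\xi$ meets all fibers.
\end{proof}

Valuations of rank one will be written as absolute values.

\begin{lem}
\label{l:perturb}
Let $E \subset E(b)$ be an extension of fields with nonarchimedean absolute
values whose residue field extension is not algebraic. There is an $r > 0$
with the following property. If $\delta$ belongs to a valued extension of
$E(b)$ and $|\delta| < r$, then
\[
|P(b+\delta) - P(b)| \le \frac{|\delta|}{r}\,|P(b)|
\quad\text{for all } P \in E[x].
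\]
In particular, $b \mapsto b + \delta$ defines an isometry
$E(b) \to E(b+\delta)$ that does not change residues.
\end{lem}

\begin{proof}
Let $E^a$ be an algebraic closure of $E$. Extend the absolute value to
$E^a(b)$, and let $r$ be the distance from $b$ to $E^a$. It does not depend on
the extension, since all extensions are conjugate. It is positive, because the
residue field of the completion of $E^a$ is algebraic over that of $E$. Now
$P(b+\delta)/P(b)$ is the product of the factors $1 + \delta/(b - \alpha)$
over the roots $\alpha$ of $P$.
\end{proof}

Suppose next that $\kappa$ is algebraically closed. Let $M$ be an extension of
$\kappa$ of transcendence degree $d$, generated by a finite dimensional
$\kappa$-vector space $\Lambda \subset M$. A \emph{general} element of
$\Lambda$ is one that avoids a suitable finite union of proper subspaces. The
differentials of the elements of $\Lambda$ span $\Omega_{M/\kappa}$, so the
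differential of a general element lies outside any given proper subspace of
$\Omega_{M/\kappa}$. Hence $d$ successively general elements form a separating
transcendence basis. Over any given separating transcendence basis, a general
element of $\Lambda$ is primitive, since there are finitely many intermediate
fields.

When $d = n-1$, we call an $n$-tuple of generators of $M$ \emph{good} if any
$n-1$ of its entries form a separating transcendence basis. By the above,
every $n$-tuple of generators becomes good after an invertible $\kappa$-linear
change.

\begin{lem}
\label{l:good}
Any two good tuples are connected by a chain of good tuples in which
consecutive members differ in at most one entry.
\end{lem}

\begin{proof}
Let $\Lambda$ be the span of the entries of both tuples. A good tuple remains
good when one entry is replaced by a general element of $\Lambda$: that
element is primitive over the other $n-1$ entries, and its differential is
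independent of the differentials of any $n-2$ of them. For $j = 1,\dots,n$ in
turn, replace the $j$-th entry of both tuples by the same general element. At
the end the tuples agree.
\end{proof}

\section{The rank one case}
\label{s:rank1}

In this section $V$ is a valuation ring of rank one, containing an
algebraically closed field $\kappa$ that maps onto the residue field. The key
step toward Theorem~\ref{t:main} is the following.

\begin{thm}
\label{t:rank1}
Let $X$ be a family over $V$ whose generic fiber is rational over $K$ and
whose closed fiber $X_0$ is rational. Then $X \times \P^1$ is rational over
$V$. Moreover, the trivialization can be chosen to induce any given birational
map $X_0 \times \P^1 \rat \P^{n+1}$.
\end{thm}

We begin by reformulating the problem. Let $L = \kappa(u_1,\dots,u_n)$, and
let $F$ be the completion of $K(u_1,\dots,u_n)$ for the Gauss absolute value.
We view $L$ both as a subfield and as the residue field of $F$. The ring
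$K \otimes_\kappa L$ is dense in $F$, as one sees by expanding inverses in
geometric series, and $|\sum c_i e_i| = \max |c_i|$ whenever $c_i \in K$ and
the $e_i \in L$ are linearly independent over $\kappa$.

A \emph{frame} is a tuple $z = (z_1,\dots,z_n) \in F^n$ such that $K(z)$ is
dense in $F$. Its entries are algebraically independent over $K$, so it
defines an absolute value $|h|_z = |h(z)|$ on $K(x_1,\dots,x_n)$. Let
$|\cdot|_z^+$ be the Gauss extension of $|\cdot|_z$ to $K(x_0,\dots,x_n)$ with
respect to the variable $x_0$.

A $K$-automorphism $\gamma$ of $K(x_0,\dots,x_n)$ sends an absolute value
$|\cdot|$ to $|\gamma(\cdot)|$. Let $G$ be the group generated by
\begin{itemize}
\item the \emph{constant} automorphisms, namely those induced by
$\kappa$-automorphisms of $\kappa(x_0,\dots,x_n)$;
\item the \emph{elementary} automorphisms, which fix $x_1,\dots,x_n$ and send
$x_0$ to $ax_0 + b$, where $a \in K^*$ and $b \in K(x_1,\dots,x_n)$.
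\end{itemize}
Two frames $z$ and $z'$ are \emph{equivalent} if $|\cdot|_z^+$ and
$|\cdot|_{z'}^+$ lie in the same $G$-orbit. An invertible $\kappa$-linear
change takes a frame to an equivalent one. Note that $|\cdot|_u^+$ is the
Gauss absolute value, and that it is fixed by the constant automorphisms.

\begin{prop}
\label{p:frames}
Every frame is equivalent to $u = (u_1,\dots,u_n)$.
\end{prop}

The proof is divided into four lemmas. The first provides best approximations,
which is not automatic when $V$ is not discrete.

\begin{lem}
\label{l:nearest}
Let $\kappa \subset M \subset L$ be a subfield, and let
$z_1,\dots,z_d \in F$ be integral elements whose residues $a_1,\dots,a_d$ form
a separating transcendence basis of $M$. Then the closure of
$K(z_1,\dots,z_d)$ has an extension $E \subset F$, of degree $[M:\kappa(a)]$
and with residue field $M$, such that every $h \in F \smallsetminus E$ can be
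written as
\[
h = e + c h', \qquad e \in E,\quad c \in K^*,\quad |h'| = 1,\quad
\bar h' \notin M.
\]
In particular, $z \in F^n$ is a frame if and only if the residue field of
$K(z)$ is $L$.
\end{lem}

\begin{proof}
Write $M = \kappa(a)(\theta)$. The closure $E_0$ of $K \otimes M$ is a field,
namely the extension of degree $[M:\kappa(a)]$ of the closure of $K(a)$
generated by $\theta$. Both $K(a)$ and $K(z_1,\dots,z_d)$ carry the Gauss
absolute value. By Hensel's lemma, $a_i \mapsto z_i$ therefore extends to an
isometric $K$-embedding $\sigma \colon E_0 \to F$ with
$|\sigma(\theta) - \theta| < 1$. Let $E = \sigma(E_0)$.

Choose $\rho < 1$ bounding $|\sigma(\theta) - \theta|$ and all $|z_i - a_i|$.
The integral elements $h \in E_0$ with $|\sigma(h) - h| \le \rho$ form a
closed $V$-algebra, which contains the inverses of its elements of absolute
value one. It thus contains $M$, and so it is the whole unit ball of $E_0$.
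Scaling by elements of $K$, we get $|\sigma(h) - h| \le \rho|h|$ for all
$h \in E_0$.

A $\kappa$-linear projection $\bar\pi \colon L \to M$ extends to a $K$-linear
projection $\pi \colon F \to E_0$ of norm one, which induces $\bar\pi$ on
residues. For $h \in E_0$ we have $|\pi\sigma(h) - h| \le \rho|h|$, so
$\pi\sigma$ is a bijection of $E_0$. Given $h \in F \smallsetminus E$, there
is therefore an $e \in E$ with $\pi(e) = \pi(h)$. Choose $c \in K$ with
$|c| = |h-e|$. The residue of $h' = (h-e)/c$ is a nonzero element of
$\ker\bar\pi$, so it is not in $M$.

Finally, if $K(z)$ has residue field $L$, apply the above with $M = L$ to
lifts of the $u_i$ in $K(z)$. It gives $E = F$, so $K(z)$ is dense. The
converse is clear.
\end{proof}

The next lemma is the reason for introducing the variable $x_0$.

\begin{lem}
\label{l:exchange}
Two frames that differ in only one entry are equivalent.
\end{lem}

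\begin{proof}
Write the frames as $(z',a)$ and $(z',b)$, with $z' \in F^{n-1}$.
Lemma~\ref{l:perturb} applies to $K(z') \subset K(z',b)$. By that lemma and
Lemma~\ref{l:nearest}, a small perturbation of $b$ gives a frame with the same
absolute value $|\cdot|_{(z',b)}$. We may thus assume that $b \in K(z',a)$.

Let $F\langle y\rangle$ be the Tate algebra in one variable, with its Gauss
norm. Pick $\epsilon \in K^*$ with $|\epsilon| < r$, where $r$ is as in
Lemma~\ref{l:perturb}. For every nonzero polynomial $P$ over $K(z')$, the
element $P(b+\epsilon y)/P(b)$ is at distance less than one from $1$, and so
is a unit of $F\langle y\rangle$. Since $K(z',b)$ is dense in $F$, we obtain
an isometric embedding
\[
\sigma \colon F \to F\langle y\rangle, \qquad \sigma(b) = b + \epsilon y,
\]
which fixes $K(z')$ and does not change residues. The constant term of
$\sigma(h)$ is $h$.

As $\sigma(b) \ne b$ and $b \in K(z',a)$, we have $\sigma(a) \ne a$. Choose
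$c \in K$ with $|c| = |a - \sigma(a)|$. The series $(a - \sigma(a))/c$ has
norm one and no constant term, so it reduces to a nonconstant polynomial in
$L[y]$. Choose $g \in K(x_1,\dots,x_n)$ with $|g(z',b) - a| < |c|$. Applying
$\sigma$ gives $|g(z',b+\epsilon y) - \sigma(a)| < |c|$, so
\[
y' := \frac{a - g(z',b+\epsilon y)}{c}
\]
reduces to the same polynomial. In particular its residue is transcendental
over $L$, which is the residue field of $K(z',b+\epsilon y)$. Consider the
tuples
\[
(y,z',a), \qquad (b + \epsilon y, z', a), \qquad (a, z', b+\epsilon y),
\qquad (y', z', b + \epsilon y).
\]
Each is obtained from the previous one by an elementary automorphism or a
permutation. The first induces $|\cdot|^+_{(z',a)}$ on $K(x_0,\dots,x_n)$, and
the last induces $|\cdot|^+_{(z',b)}$.
\end{proof}

We now single out a class of frames. A \emph{type} is a triple $(a,g,c)$, with
$a \in L^n$, $g \in V[x_1,\dots,x_n]$ and $c \in K$, such that $0 < |c| < 1$,
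$\bar g(a) = 0$, and some partial derivative of $\bar g$ is nonzero at $a$. A
frame $z$ is a \emph{tube} of type $(a,g,c)$ if its entries are integral,
$\bar z = a$, and $g(z)/c$ is integral with a residue $w$ such that
$\kappa(a,w)$ has transcendence degree $n$.

In this situation $M = \kappa(a)$ has transcendence degree $n-1$, so $a$ is
the generic point of a hypersurface $S \subset \A^n_\kappa$. The scheme
$\{g(x) = cs\} \subset \A^{n+1}_V$, with coordinates $(x_1,\dots,x_n,s)$, is
smooth over $V$ at the generic point $(a,w)$ of $S \times \A^1$. By
Lemma~\ref{l:local}, its local ring there is a valuation ring of
$K(x_1,\dots,x_n)$. It is dominated by the valuation ring of $|\cdot|_z$, and
hence equal to it. We conclude that
\begin{equation}
\label{eq:tube}
L = M(w), \quad\text{and}\quad |\cdot|_z \text{ depends only on the type of } z.
\end{equation}

\begin{lem}
\label{l:reduce}
Every frame is equivalent to $u$ or to a tube.
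\end{lem}

\begin{proof}
Rescaling the entries one at a time, we see that each equivalence class
contains frames with integral entries. Ascending chains of subfields of the
finitely generated extension $L/\kappa$ are stationary, so among these frames
we can choose one, $z$, for which $M = \kappa(\bar z)$ is maximal. Let $d$ be
the transcendence degree of $M$. If $d = n$, then $|\cdot|_z$ is the Gauss
absolute value and we are done. Assume that $d < n$.

After a linear change, $\bar z_1,\dots,\bar z_d$ form a separating
transcendence basis of $M$ and $\theta = \bar z_{d+1}$ is a primitive element.
Let $E$ be as in Lemma~\ref{l:nearest}. We have $z_{d+1} \notin E$, for
otherwise $K(z) \subset E(z_{d+2},\dots,z_n)$ would have a residue field of
transcendence degree less than $n$. Write $z_{d+1} = e + ch'$ as in that
lemma. The condition $\bar h' \notin M$ implies that $|c|$ is the distance
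from $z_{d+1}$ to $E$. Since $\theta \in M$, we get $|c| < 1$ and
$\bar e = \theta$.

The minimal polynomial $Q$ of $e$ over the closure of $K(z_1,\dots,z_d)$ has
integral coefficients. By comparing degrees, $\bar Q$ is the minimal
polynomial of $\theta$. Thus $\bar Q'(\theta) \in M^*$, and $Q(z_{d+1})/c$ has
residue $\bar Q'(\theta)\bar h' \notin M$. Approximate the coefficients of $Q$
by elements of $K(z_1,\dots,z_d)$ with error less than $|c|$, and clear
denominators using a polynomial of Gauss norm one. We obtain
$g \in V[x_1,\dots,x_{d+1}]$ such that $(\bar z,g,c)$ is a type and $g(z)/c$
is integral, with residue $w \notin M$. If $M(w)$ has transcendence degree
$n$, then $z$ is a tube.

Suppose that $M(w)$ has transcendence degree at most $n-1$. Choose
successively general $\kappa$-linear forms $\ell_1,\dots,\ell_n$ in
$(x_1,\dots,x_n,s)$, and put $z'_i = \ell_i(z,g(z)/c)$. Then
$\kappa(\bar z') = M(w)$, and the gradients of $\bar g,\ell_1,\dots,\ell_n$
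are linearly independent at $(\bar z,w)$. Let $F'$ be the closure of $K(z')$.
The system
\[
g(x) = cs, \qquad \ell_i(x,s) = z'_i \quad (1 \le i \le n)
\]
is defined over $F'$, and its reduction has the simple solution $(\bar z,w)$
in the residue field of $F'$. By Hensel's lemma this solution lifts to $F'$,
and the lift is unique in $F$. Hence the entries of $z$ lie in $F'$, and $z'$
is a frame.

The span of the $x_i$ and the span of the $\ell_i$ are hyperplanes in a space
of dimension $n+1$, so they have a common subspace of dimension $n-1$. After
linear changes, $z$ and $z'$ therefore differ in only one entry. They are
equivalent by Lemma~\ref{l:exchange}, contradicting the maximality of $M$.
\end{proof}

\begin{lem}
\label{l:tubes}
Every tube is equivalent to $u$.
\end{lem}

\begin{proof}
Let $z$ be a tube, with $M = \kappa(\bar z)$ and $L = M(w)$. We first show
that all tubes whose residues generate $M$ are equivalent. After linear
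changes, we need only consider tubes whose residues form good tuples.

Let $(a',g',c')$ be a type such that $a'$ is a good tuple of generators of $M$
differing from $\bar z$ in at most one entry, say the last. We have
$\sum_i \partial_i\bar g'(a')\,da'_i = 0$, and $da'_1,\dots,da'_{n-1}$ are
independent, so $\partial_n\bar g'(a') \ne 0$. By Hensel's lemma there is an
integral element $b \in F$ with
\[
\bar b = a'_n, \qquad g'(z_1,\dots,z_{n-1},b) = c'w.
\]
The residue field of $K(z_1,\dots,z_{n-1},b)$ contains $M(w) = L$. Thus
$(z_1,\dots,z_{n-1},b)$ is a frame by Lemma~\ref{l:nearest}. It is a tube of
type $(a',g',c')$, and it is equivalent to $z$ by Lemma~\ref{l:exchange}. Every
good tuple is part of a type: take for $g'$ the irreducible relation among its
entries. So Lemma~\ref{l:good} shows that $z$ is equivalent to a tube of any
prescribed type whose first member is a good tuple of generators of $M$. The
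claim now follows from \eqref{eq:tube}.

It remains to find one tube whose residues generate $M$ and which is
equivalent to $u$. Let $B$ be a variety with function field $M$. The equality
$M(w) = \kappa(u)$ gives a birational map $B \times \A^1 \rat \A^n$. After
translating $w$ by a general constant, this map is a local isomorphism at the
generic point of $B \times \{0\}$. In other words,
\[
M[w]_{(w)} = \kappa[u]_{(g(u))}
\]
for an irreducible polynomial $g$ over $\kappa$. Fix $c \in K$ with
$0 < |c| < 1$. Let $\gamma$ be the automorphism of $K(u)$ that fixes
$K \otimes M$ and sends $w$ to $cw$, and put $z^0 = \gamma(u)$. This is a
frame, since $K(z^0) = K(u)$. For $h \in M[w]_{(w)}$, the element $\gamma(h)$
is integral with residue $h(0)$. It follows that $\kappa(\bar z^0) = M$, and
that $g(z^0)/c$ has residue in $M^*w$. So $z^0$ is a tube.

Identify $x_i$ with $u_i$ for $i \ge 1$, and extend $\gamma$ by
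$\gamma(x_0) = x_0$. Then $|\cdot|^+_{z^0} = |\gamma(\cdot)|^+_u$. Let $\tau$
be the constant automorphism given by the $M$-automorphism of
$L(x_0) = M(w,x_0)$ that exchanges $w$ and $x_0$. Then $\tau\gamma\tau$ is the
elementary automorphism $x_0 \mapsto cx_0$. Hence $\gamma \in G$, and $z^0$ is
equivalent to $u$.
\end{proof}

Proposition~\ref{p:frames} follows from the last two lemmas.

\begin{proof}[Proof of Theorem~\ref{t:rank1}]
Give $K(X)$ the valuation defined by $X_0$. Since $X_0$ is rational,
Lemma~\ref{l:local} identifies the completion of $K(X)$ with $F$. Write
$K(X) = K(z_1,\dots,z_n)$. Then $z$ is a frame, and the valuation of
$K(X \times \P^1)$ defined by $X_0 \times \P^1$ is $|\cdot|^+_z$. By
Proposition~\ref{p:frames}, this is the Gauss valuation for some system of
generators, so $X \times \P^1$ is rational over $V$ by Lemma~\ref{l:local}.
For the last assertion, compose with a constant automorphism.
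\end{proof}

\section{The global case}

To treat bases of any dimension we need valuations of higher rank.

\begin{prop}
\label{p:higher}
Let $V$ be a valuation ring of finite rank that contains $k$ and has an
algebraically closed fraction field $K$. If $X$ is a family over $V$ all of
whose fibers are rational, then $X \times \P^1$ is rational over $V$.
\end{prop}

\begin{proof}
We use induction on the rank, the case of rank zero being trivial. Let $\fp$
be the prime of height one. Lift to $V_\fp$ a transcendence basis of its
residue field over $k$. The algebraic closure in $K$ of the field generated by
these lifts is contained in $V_\fp$ and maps onto the residue field. So
Theorem~\ref{t:rank1} applies over $V_\fp$.

Let $\O$ be the local ring of $X \times \P^1$ at the generic point of the
closed fiber, and let $\fq \subset \O$ correspond to the generic point of the
fiber over $\fp$. By induction, applied over $V/\fp$, the function field of
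the latter fiber is generated by elements
$\bar z_0,\dots,\bar z_n \in \O/\fq$ with algebraically independent residues.
By Theorem~\ref{t:rank1}, they lift to elements $z_0,\dots,z_n \in \O_\fq$
that generate $K(X \times \P^1)$. Since $\O$ is a valuation ring,
$\fq\O_\fq = \fq$, and hence $z_i \in \O$. We conclude by
Lemma~\ref{l:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(a) Let $K$ be an algebraic closure of $k(T)$, and let $V \supset k$ be a
valuation ring of $K$ with a center on $T$. It has finite rank and all its
residue fields are algebraically closed, so $X_V \times \P^1$ is rational over
$V$ by Proposition~\ref{p:higher}. The isomorphism can be taken between
quasi-compact open sets. It then descends to a finitely generated
$k$-subalgebra $A \subset V$ such that $\Spec V \to T$ factors through
$\Spec A$. The points of $\Spec A$ over which these open sets have nonempty
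fiber form an open neighborhood of the center of $V$. After inverting an
element of $A$ that is a unit in $V$, we may thus assume that
$X_A \times \P^1$ is rational over $A$.

The Zariski--Riemann space of valuation rings of $K$ centered on $T$ is
quasi-compact. Hence there are finitely many such algebras $A_1,\dots,A_m$
with the property that every $V$ contains one of them. Embed $\Spec A_i$ as an
open subset of a variety $T_i$ proper over $T$, and let $T'$ be the closure of
the image of $\Spec K$ in $T_1 \times_T \dots \times_T T_m$. This is an
alteration of $T$. Each point of $T'$ is the center of some $V$, so the
preimages $T'_i$ of the $\Spec A_i$ cover $T'$.

(b) Let $K = k(T)$. A birational parameterization of the generic fiber
identifies the function field of $X \times \P^1$ with $K(x_0,\dots,x_n)$. For
each closed point $q \in T$, the fiber of $X \times \P^1$ over $q$ defines an
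absolute value $|\cdot|_q$ on this field. It equals the Gauss absolute value
$\|\cdot\|_q$ for all but finitely many $q$. By Proposition~\ref{p:frames} it
always lies in the $G$-orbit of $\|\cdot\|_q$; note that $G$ does not depend
on $q$. We need a single $K$-automorphism taking $|\cdot|_q$ to $\|\cdot\|_q$
for all $q$.

We claim that, given any collection of absolute values with these two
properties, a point $p$, and an elementary automorphism
$\gamma \colon x_0 \mapsto ax_0 + b$, there is a $K$-automorphism that acts
like $\gamma$ on $|\cdot|_p$ and fixes $|\cdot|_q$ for all $q \ne p$. Let
$\Sigma$ be a finite set containing $p$ and all points where
$|\cdot|_q \ne \|\cdot\|_q$. By weak approximation, choose $\alpha \in K$
close to $1$ at $p$ and close to $0$ at the other points of $\Sigma$, and put
$a' = 1 + \alpha(a-1)$ and $b' = \alpha b$. Then $a' \ne 0$, so the set
$\Sigma'$ of points $q \notin \Sigma$ with $|a'|_q \ne 1$ or $\|b'\|_q > 1$ is
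finite. Choose $\beta \in K$ close to $0$ on $\Sigma$, with
$|\beta|_q \ge \max\{1,|a'|_q,\|b'\|_q\}$ on $\Sigma'$. Let $\gamma'$ be the
automorphism that fixes $x_1,\dots,x_n$ and satisfies
\[
\gamma'(x_0) = \frac{(a' + \beta x_1)\,x_0 + b'}{1 + \beta x_1}.
\]
For $q \notin \Sigma$ we have
$\|a' + \beta x_1\|_q = \|1 + \beta x_1\|_q \ge \|b'\|_q$, so $\gamma'$ fixes
$\|\cdot\|_q$. Moreover, $\gamma'(x_0)$ is as close as we wish to
$\gamma(x_0)$ for $|\cdot|_p$, and to $x_0$ for $|\cdot|_q$ when
$q \in \Sigma \smallsetminus \{p\}$. These absolute values have residue fields
of transcendence degree $n+1$, so Lemma~\ref{l:perturb} applies with
$E = K(x_1,\dots,x_n)$ and proves the claim.

Now let $p$ be a point with $|\cdot|_p \ne \|\cdot\|_p$. Take a sequence of
constant and elementary automorphisms that brings $|\cdot|_p$ to
$\|\cdot\|_p$, and apply them in turn to the whole collection, replacing each
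elementary one by the automorphism given by the claim. For $q \ne p$, each
step keeps $|\cdot|_q$ in its $G$-orbit, and fixes it if it is Gauss. So the
number of points where $|\cdot|_q \ne \|\cdot\|_q$ drops. By induction we
obtain a birational map $X \times \P^1 \rat \P^{n+1} \times T$ over $T$ that
is a local isomorphism at the generic point of every fiber.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
It suffices to show that every $t \in T$ lies in $\Rat(f)$. After extending
the ground field, we may assume that $k$ is uncountable and $t$ is closed.
Spreading out a parameterization of the geometric generic fiber shows that
$\Rat(f)$ contains a dense open set. Pass to the normalization of a curve
through $t$ meeting this set, then to a finite cover, and then to a
neighborhood of a point over $t$. We are reduced to the case in which $T$ is a
smooth curve, the generic fiber is rational over $k(T)$, and all closed fibers
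other than $X_t$ are rational. In this setting $X_t$ is rational if it is a
separably rationally connected threefold, by \cite[Theorem~3.1]{dFF13}, and
also if $f$ is smooth and the characteristic is zero, by
\cite[Theorem~1]{KT19}.
\end{proof}

\begin{rmk}
For threefolds the theorem also gives a criterion that involves no extra
variable. Say that $X$ is \emph{ruled over $T$} if an open subset meeting all
fibers is $T$-isomorphic to an open subset of $Y \times \P^1$, for some family
$Y \to T$. Then a family of rational threefolds over a smooth curve is rational
over some finite cover of the curve if and only if it is ruled over some
finite cover. Indeed, the geometric fibers of $Y$ are stably rational
surfaces, hence rational by Castelnuovo's criterion, and
Theorem~\ref{t:main}(b) applies to $Y$ after a further finite base change.
\end{rmk}

\section{The extra variable is necessary}

We now work over $\C$, with $n \ge 2$, and use the terminology of
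\cite{KM98}. The family in Theorem~\ref{t:sharp} will be a degeneration of
$\P^n$ to the cone over a rational hypersurface with small multiplicities.

\begin{eg}
\label{ex:S}
Let $e = 3(n+1)$, and let $S \subset \P^n$ be the image of the hyperplane
$\Pi = \{\sum y_i = 0\}$ under the map $(y_i) \mapsto (y_i^e)$. The translates
of $\Pi$ under the Galois group of this map are distinct, so $\Pi \to S$ is
finite and birational. Thus $S$ is a rational hypersurface of degree
$d = e^{n-1} > n+1$. We claim that
\begin{equation}
\label{eq:mult}
\mult_p S \le 3e^{n-2} = \frac{d}{n+1} \quad\text{for all } p \in S.
\end{equation}
The multiplicity is the sum, over the preimages $y \in \Pi$ of $p$, of the
Samuel multiplicities of the ideals $\fm_p\O_{\Pi,y}$. We may assume that the
nonzero coordinates of $p$ are those of index $0,\dots,r$, where $r \ge 1$,
and normalize $y_0 = 1$.

Suppose that $r < n$. There are at most $e^{r-1}$ preimages, since $y_r$ is
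determined by $y_1,\dots,y_{r-1}$. At a preimage with coordinates $\alpha_i$,
the ideal contains the system of parameters
$y_1 - \alpha_1,\dots,y_r - \alpha_r,y_{r+1}^e,\dots,y_{n-1}^e$, so it has
multiplicity at most $e^{n-r-1}$. The sum is at most $e^{n-2}$.

If $r = n$, each preimage contributes $1$. There are $e^{n-2}$ choices for
$y_1,\dots,y_{n-2}$, and each determines $b = y_{n-1} + y_n$. The complex
absolute values of $y_{n-1}$ and $y_n$ are determined by $p$. If $b \ne 0$
this leaves at most two possibilities, because two circles with distinct
centers meet at most twice. At most $e^{n-3}$ choices give $b = 0$ (none if
$n = 2$), and each of them leaves at most $e$ possibilities. This proves
\eqref{eq:mult}.
\end{eg}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Let $S = \{g = 0\}$ be as in Example~\ref{ex:S}, and put $c = (n+1)/d < 1$.
There is a rational $d$-canonical form $\omega$ on $\P^n$ with
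$\frac1d\operatorname{div}(\omega) = -cS$. By \eqref{eq:mult}, the divisor
$cS$ has multiplicity at most one everywhere, so the pair $(\P^n,cS)$ is
canonical \cite[3.14]{Kol97}. This means that $\omega$ has no pole along any
divisor over $\P^n$ other than $S$.

Consider the family
\[
X = \{\, g(x_0,\dots,x_n) = t\,y \,\} \subset \P(1,\dots,1,d) \times \A^1.
\]
The projection $X \rat \P^n \times \A^1$ is an isomorphism over $t \ne 0$. The
fiber $X_0$ is a cone over $S$, with function field $\C(S)(y)$, and so it is a
rational variety. Suppose that $X_T$ is rational over $T$, for some $T$ as in
the statement. After a further base change, $T$ is a smooth affine curve with
a single point $0$ over the origin. Let $z_1,\dots,z_n$ define an open
embedding $U \subset \A^n \times T$, where $U \subset X_T$ is an open set that
meets $X_0$ and avoids its vertex.

\emph{Step 1: a divisor through $S$.}
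The restrictions of the $z_i$ generate $\C(S)(y)$, so one of them, say that of
$z_1$, is transcendental over $\C(S)$. For general $\lambda \in \C$, the set
$U \cap X_0 \cap \{z_1 = \lambda\}$ then dominates $S$. Let
$H \subset \P^n \times T$ be the closure of the image of
$U \cap \{z_1 = \lambda\}$. It is a prime divisor that dominates $T$ and
contains $S \times \{0\}$. Let $\eta$ be the generic point of
$S \times \{0\}$, let $P = \P^n \times \{0\}$, and let $m \ge 1$ be the
coefficient of $S$ in $H|_P$.

On the generic fiber of $\P^n \times T$, the $z_i$ define a Cremona
transformation taking $H$ to a hyperplane. Its base scheme has codimension at
least two, so the closure of the base scheme does not contain $\eta$. Blowing
up this closure and resolving singularities, we get a smooth variety $W$ and a
projective birational morphism $W \to \P^n \times T$ that is an isomorphism
over $\eta$. We keep the names $P$ and $H$ for the proper transforms, and set
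\[
\Delta = P + \frac cm H.
\]
Near $\eta$ we have $(\Delta - P)|_P = cS$, so $(W,\Delta)$ is plt there by
inversion of adjunction \cite[Theorem~5.50]{KM98}. On a general fiber of
$W \to T$, the Cremona transformation is a birational morphism to $\P^n$. The
preimages of general lines lie in the locus where it is an isomorphism, and
$K_W + \Delta$ has degree $-(n+1) + c/m < 0$ on them.

Let $(W_0,\Delta_0)$ be a $\Q$-factorial dlt modification of $(W,\Delta)$
\cite[Theorem~3.1]{KK10}. Thus $W_0 \to W$ is projective and birational, it
extracts only divisors of discrepancy at most $-1$, and $\Delta_0$ is the
proper transform of $\Delta$ plus the reduced exceptional divisor. Since $W$
is smooth, the modification is an isomorphism over the plt locus, which
contains $\eta$ and the curves just described. In particular,
$K_{W_0} + \Delta_0$ is not pseudoeffective over $T$. By
\cite[Corollaries~1.3.3 and~1.4.2]{BCHM10}, applied after adding a small ample
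divisor, a $(K_{W_0}+\Delta_0)$-minimal model program with ample scaling over
$T$,
\[
(W_0,\Delta_0) \rat (W_1,\Delta_1) \rat \cdots \rat (W_r,\Delta_r),
\]
ends with an extremal contraction of fiber type. All these pairs are dlt.

\emph{Step 2: no contraction affects $\eta$.}
Suppose that $W \rat W_i$ is a local isomorphism at $\eta$, as is the case for
$i = 0$. Let $S_i \subset P_i$ be the proper transforms of $S \subset P$. The
divisor $P_i$ is normal, and adjunction gives
\[
(K_{W_i} + \Delta_i)|_{P_i} = K_{P_i} + D_i,
\]
where $D_i$ is effective and has coefficient $c$ along $S_i$. This class is
represented by
\[
N_i = \tfrac1d\operatorname{div}_{P_i}(\omega) + D_i.
\]
By the choice of $\omega$, the divisor $N_i$ is effective and its support does
not contain $S_i$.

Assume that the extremal contraction of $W_i$ performed by the program is not
a local isomorphism at $\eta$. Then every point of $S_i$ lies on a contracted
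curve. Choose a point of $S_i$ that is neither in the support of $N_i$ nor on
a component of the fiber over $0$ other than $P_i$. An irreducible contracted
curve through this point lies in that fiber, hence in $P_i$, and it is not
contained in the support of $N_i$. So $K_{W_i} + \Delta_i$ has nonnegative
degree on it, which is impossible.

The contraction is therefore a local isomorphism at $\eta$, and so is
$W \rat W_{i+1}$ when $i < r$. By induction the same holds for the last
contraction. This is a contradiction, since that contraction is of fiber type.
\end{proof}

\end{document}
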